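\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\cP{{\mathcal P}}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}

\begin{document}
\title[Global regularity for $1d$ quasilinear Schr\"odinger flows]{On global regularity for quasilinear Schr\"odinger flows and the Euler--Korteweg system in $1d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of modified energies we prove that smooth solutions of any size are global for a class of quasilinear Schr\"odinger flows from the line or the circle into a compact surface. It follows that a smooth solution of the $1d$ Euler--Korteweg system, with arbitrary capillarity, can break down only if the density approaches zero or infinity, and that it is global below an explicit energy threshold. We also obtain large global solutions for the quasilinear NLS of superfluid films and relativistic plasmas. The Sobolev norms of these solutions grow at most exponentially on the circle and at most polynomially on the line.
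\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the global Cauchy problem for the family of quasilinear Schr\"odinger equations
\begin{equation}\label{flow}
\begin{cases}
\partial_t u=a(u)\,J\nabla_x\partial_x u+X(u),\quad (t,x)\in\R\times M,\\
u(0,x)=\varphi(x),
\end{cases}
\end{equation}
where $M=\R$ or $M=\T=\R/2\pi\Z$. The unknown takes values in a closed oriented Riemannian surface $(\Sigma,g)$, with Levi-Civita connection $\nabla$ and rotation $J$ of angle $\pi/2$. The function $a>0$ and the vector field $X$ are smooth on $\Sigma$. Sobolev norms of $\partial_xu$ are defined through $\nabla_x$, and $H^\infty=\bigcap_kH^k$. By a \emph{smooth solution} we mean a $C^\infty$ map such that $\partial_xu$ is bounded in every $H^k(M)$ on compact time intervals.

When $X=-aJ\nabla F$, the energy
\[
\int_M\Big(\frac12|\partial_xu|_g^2+F(u)\Big)dx
\]
is conserved, and \eqref{flow} is its Hamiltonian flow for an area form which need not be the Riemannian one. Two special cases, with non compact targets, motivate this work. The first is the Euler--Korteweg system for capillary fluids,
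\begin{equation}\label{EK}
\begin{cases}
\partial_t\rho+\partial_x(\rho v)=0,\\
\partial_tv+v\partial_xv+\partial_xG'(\rho)=\partial_x\big(K(\rho)\partial_x^2\rho+\frac12K'(\rho)(\partial_x\rho)^2\big).
\end{cases}
\end{equation}
The second is the quasilinear NLS
\begin{equation}\label{QNLS}
i\partial_t\psi+\partial_x^2\psi+\lambda\, h'(|\psi|^2)\,\partial_x^2\big(h(|\psi|^2)\big)\psi=f(|\psi|^2)\psi .
\end{equation}

The local theory is well developed: see \cite{BDD1,BDD2,BMM} for \eqref{EK}, and \cite{CJS,KPV,MMT,Po} for quasilinear Schr\"odinger equations. It requires more regularity than the energy controls, so the conservation law does not make solutions global. For instance, the orbital stability of solitary waves proved in \cite{BDDJ,CJS} holds only as long as the solution exists.

Global results are of two kinds. The first concerns constant $a$, for which \eqref{flow} is the Schr\"odinger map equation (see \cite{CSU,DW,RRS,WZ}). For \eqref{EK} this is the capillarity $K=c/\rho$, where the Madelung transform leads to a semilinear NLS \cite{CDS}. The second concerns small data. In higher dimensions we refer to \cite{AH,BHS}, and for long time existence on the circle to \cite{FI}. On the line, Ifrim and Tataru \cite{IT3} proved global existence of small solutions for defocusing cubic quasilinear flows with phase rotation symmetry, and a lifespan $\varepsilon^{-8}$ without the defocusing condition. To our knowledge, global regularity has remained open for \eqref{QNLS} with large data, and for \eqref{EK} with a general capillarity even for small data. Our aim is to settle both questions.

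We rely on the idea of Planchon, Tzvetkov and Visciglia \cite{PTV}, who estimated Sobolev norms for semilinear NLS on compact manifolds. They measure regularity by time derivatives and correct the resulting energy by integration by parts, until the remainder can be handled by a dispersive estimate that loses derivatives. In our setting this leads to
\[
E_k(u)=\int_Ma(u)^k\,|\nabla_x^k\partial_xu|_g^2\,dx,
\]
which for even $k$ is the principal part of $\|\nabla_t^{k/2}\partial_xu\|_{L^2}^2$. The weight $a^k$ is exactly what allows the cubic part of $\frac d{dt}E_k$ to be removed by a local correction. For cubic modified energies in a quasilinear problem see also \cite{HITW}.

Two new difficulties arise. First, the metric seen by the solution is controlled only in $H^1$, and we cannot quote a linear Strichartz estimate. Instead we insert the densities of the modified energies into a bilinear virial identity of the type found in \cite{CGT,PV}. The use of corrected densities in such identities, and the splitting of a quartic symbol into a nonresonant part and null forms, are due to Ifrim and Tataru \cite{IT1,IT3} (see also \cite{IMT}). A related div-curl argument was used by Wang and Zhou \cite{WZ} for periodic Schr\"odinger maps. Second, around a large solution there is no phase rotation symmetry. Resonant interactions of three waves with one therefore survive, and so do quintic terms which Sobolev embedding does not control. We show that both can be expressed through null forms.

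Our first result is the following.

\begin{theorem}\label{main}
For every smooth $\varphi:M\to\Sigma$ with $\partial_x\varphi\in H^\infty(M)$, problem \eqref{flow} has a unique global smooth solution. If $\sup_t\|\partial_xu(t)\|_{L^2}<\infty$, then for every $k\geq1$
\begin{equation}\label{expo}
\|\partial_xu(t)\|_{H^k(M)}\leq Ce^{C|t|}.
\end{equation}
If moreover $M=\R$, and $\mathrm{div}X=\nabla_Xa=0$ on the range of $u$, then
\begin{equation}\label{poly}
\|\partial_xu(t)\|_{H^k(\R)}\leq C(1+|t|)^{2k}.
\end{equation}
\end{theorem}

\begin{rem}
Global existence and \eqref{expo} come from iterating one inequality, proved for arbitrarily large $k$: if $N^{2k}=1+\max_{[0,T]}E_k(u)$, then
\begin{equation}\label{key}
|E_k(u(T))-E_k(u(0))|\lesssim TN^{2k}+N^{2k-\frac12}.
\end{equation}
The constant depends on $u$ only through $\sup_{[0,T]}\|\partial_xu\|_{L^2}$. The same borderline situation occurs for the $3d$ cubic NLS in \cite{PTV}. We do not claim that \eqref{expo} and \eqref{poly} are optimal.
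\end{rem}

We turn to \eqref{EK}, with $K>0$ and $G$ smooth on $(0,\infty)$. Its energy is
\[
H(\rho,v)=\int_M\Big(\frac12\rho v^2+\frac12K(\rho)(\partial_x\rho)^2+G(\rho)\Big)dx .
\]
For a smooth solution we require that, on compact time intervals, $\log\rho$ be bounded and $(\partial_x\rho,v)$ be bounded in every $H^k$.

\begin{theorem}\label{mainEK}
Let $\log\rho_0\in L^\infty(M)$ and $\partial_x\rho_0,v_0\in H^\infty(M)$. Then \eqref{EK} has a unique maximal smooth solution, and it can cease to exist at a finite time only if $\|\log\rho(t)\|_{L^\infty}$ is unbounded near that time.

Assume further that $G\geq0$ and $G(\bar\rho)=0$, where $\bar\rho>0$ is the mean of $\rho_0$ if $M=\T$, and $\rho_0-\bar\rho\in L^2$ if $M=\R$. If
\[
H(\rho_0,v_0)<H_*:=2\min\Big(\int_0^{\bar\rho}\sqrt{2KG}\,d\rho,\ \int_{\bar\rho}^\infty\sqrt{2KG}\,d\rho\Big),
\]
then the solution is global, and $\|(\partial_x\rho,v)(t)\|_{H^k}$ is bounded by $Ce^{C|t|}$ on $\T$ and by $C(1+|t|)^{2k}$ on $\R$.
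\end{theorem}

\begin{rem}
The first part needs no convexity of $G$. Since $H^1\subset L^\infty$, it shows that smooth perturbations of the orbitally stable waves of \cite{BDDJ} exist for all time. Adding an affine function to $G$ does not change \eqref{EK}, so the second part covers every strictly convex $G$, with $H_*>0$. For the pressure law $\rho^\gamma$, $\gamma>1$, and $K=\rho^b$ with $-2-\gamma\leq b\leq-2$, one has $H_*=\infty$.
\end{rem}

Our last result concerns \eqref{QNLS}. Let $\lambda\in\R$, let $f,h$ be real and smooth on $[0,\infty)$, and assume the ellipticity condition $1+2\lambda rh'(r)^2>0$ for all $r\geq0$. Set
\[
\Lambda(r)=\int_0^r\sqrt{1+2\lambda sh'(s)^2}\,ds,\qquad \Phi(r)=\int_0^rf(s)\,ds.
\]

\begin{theorem}\label{mainQ}
For every $\psi_0\in H^\infty(M)$, equation \eqref{QNLS} has a unique maximal solution in $\mathcal C_t(H^\infty(M))$, and it can cease to exist at a finite time only if $\|\psi(t)\|_{L^\infty}$ is unbounded near that time. If
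\begin{equation}\label{subcrit}
\lim_{r\to\infty}\Lambda(r)=\infty,\qquad\liminf_{r\to\infty}\frac{\Phi(r)}{r\Lambda(r)^2}\geq0,
\end{equation}
then the solution is global, and $\|\psi(t)\|_{H^{k+1}}$ is bounded by $Ce^{C|t|}$ on $\T$ and by $C(1+|t|)^{2k}$ on $\R$.
\end{theorem}

\begin{rem}
For the superfluid film equation ($\lambda>0$, $h(r)=r$), condition \eqref{subcrit} allows every defocusing nonlinearity, and every smooth focusing one growing like $|\psi|^p$ with $p<7$. Blow-up is known for powers $p>7$, see \cite{CJS}. The condition also holds for the relativistic model of \cite{BHS}, where $\lambda=-2$, $h(r)=\sqrt{1+r}$ and $f$ is bounded.
\end{rem}

\section{Covariant Calculus and Local Theory}

From now on $M=\R/L\Z$ with $1\leq L<\infty$, or $M=\R$, in which case $L=\infty$. No constant depends on $L$. Reversing time amounts to changing the signs of $J$ and $X$, so we only consider positive times.

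\subsection{Differential Polynomials}
We regard $T\Sigma$ as a Hermitian line bundle, with $J=i$. A section of its $s$-th tensor power is said to have \emph{spin} $s\in\Z$. Spins add under products and change sign under conjugation, and sections of spin zero are functions. For a smooth section $c$ over $\Sigma$ we write $\nabla_wc=c'w+c''\bar w$, and we abbreviate $c(u)$ to $c$.

Let $D_x,D_t$ be the covariant derivatives along a solution $u$, and put
\[
q=\partial_xu,\qquad q_j=D_x^jq .
\]
Equation \eqref{flow} reads $\partial_tu=iaq_1+X$. Hence
\begin{equation}\label{Dc}
D_xc=c'q+c''\bar q,\qquad D_tc=ia(c'q_1-c''\bar q_1)+\nabla_Xc .
\end{equation}
In particular, with $\beta=\frac12\nabla\log a$,
\begin{equation}\label{beta}
\nabla_wa=a(\bar\beta w+\beta\bar w),\qquad \nabla_w\beta=\beta_0w+\beta_2\bar w,
\end{equation}
where $\beta_0=\frac14\Delta_g\log a$ is real and $\beta_2$ has spin two.

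Let $\kappa$ be the Gauss curvature. We have $D_tq=D_x\partial_tu$, and on vectors $[D_t,D_x]=-i\kappa\,\Im(\overline{\partial_tu}\,q)$. Therefore
\begin{align}\label{Dq}
D_tq_j={}&iD_x^{j+1}(aq_1)+i\sum_{l<j}D_x^{j-1-l}\big(a\kappa\,\Re(\bar qq_1)\,q_l\big)\\
&+D_x^{j+1}X-i\sum_{l<j}D_x^{j-1-l}\big(\kappa\,\Im(\bar Xq)\,q_l\big).\nonumber
\end{align}

A \emph{monomial} is the product of a coefficient $c(u)$ and of $n$ factors $q_{j_r}$ or $\bar q_{j_r}$. It has \emph{degree} $n$, \emph{order} $\sum j_r$ and \emph{weight} $n+\sum j_r$. Let $\cP_d^w$ be the space of finite sums of monomials of spin zero, weight $w$ and degree at least $d$. Separating in \eqref{Dc} and \eqref{Dq} the terms that contain $X$, we write $\partial_t=\partial_t^0+\partial_t^X$ on such sums. Then
\[
\partial_x\cP_d^w\subset\cP_d^{w+1},\qquad\partial_t^0\cP_d^w\subset\cP_d^{w+2},\qquad\partial_t^X\cP_d^w\subset\cP_d^w,
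\]
and $\partial_t^X$ does not increase the largest index $j_r$.

We use symbols in the manner of \cite{GD}. Given signs $\epsilon_1,\dots,\epsilon_n$, define $[m]$ linearly in the polynomial $m(\xi_1,\dots,\xi_n)$ by
\[
[\xi_1^{j_1}\cdots\xi_n^{j_n}]=\prod_{\epsilon_r=+}q_{j_r}\prod_{\epsilon_r=-}(-1)^{j_r}\bar q_{j_r}.
\]
Permuting variables of equal sign does not change $[m]$. With $\Xi=\sum\epsilon_r\xi_r$ and $\Omega=\sum\epsilon_r\xi_r^2$, we have, up to terms of degree at least $n+1$,
\begin{equation}\label{symb}
\partial_x(c[m])=c[\Xi m],\qquad\partial_t^0(c[m])=iac[\Omega m].
\end{equation}

\subsection{Product Estimates}
Fix $k\geq1$, and call a sum of monomials \emph{reduced} if all its indices $j_r$ are at most $k$. Suppose that
\begin{equation}\label{hyp}
\|q\|_{L^2}\leq A,\qquad E_k(u)\leq N^{2k},\qquad N\geq1,
\end{equation}
and set $Q=1+\|q\|_{L^\infty}$. Implicit constants may depend on $k$, $A$ and $(\Sigma,g,a,X)$.

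\begin{lemma}\label{prod}
We have $Q\lesssim N^{1/2}$. Moreover, let $d\geq2$ and $w-d\leq2k$.
\begin{enumerate}
\item[(i)] If $P\in\cP_d^w$ is reduced, then $\|P\|_{L^1}\lesssim Q^{d-2}N^{w-d}$.
\item[(ii)] Every $P\in\cP_d^w$ is reduced modulo $\partial_x\cP_d^{w-1}$. In particular $|\int_MP\,dx|\lesssim Q^{d-2}N^{w-d}$.
\item[(iii)] If $j_1,j_2,j_3\leq k$ and $s=j_1+j_2+j_3\leq2k-2$, then $\|q_{j_1}q_{j_2}q_{j_3}\|_{L^2}\lesssim QN^{s+1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives $\|q_j\|_{L^2}\lesssim N^j$ for $j\leq k$, whence $Q^2\lesssim N$. In a parallel frame over $\R$, or over one period, $D_x$ is the ordinary derivative. So the Gagliardo--Nirenberg inequalities yield, for $1\leq j<k$,
\begin{equation}\label{GN}
\|q_j\|_{L^p}\lesssim Q^{1-\theta}N^{k\theta},\qquad\theta=\frac{j-1/p}{k-1/2},\qquad\frac{2k}j\leq p\leq\infty .
\end{equation}
This also holds for $(j,p)=(0,\infty)$ and $(k,2)$. Interpolating with the $L^2$ bound we get $\|q_j\|_{L^p}\lesssim Q^{1-2/p}N^j$ for $2\leq p\leq2k/j$.

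For a reduced monomial of degree $n\geq d$ and weight $w$, we can choose $j_r/2k\leq1/p_r\leq1/2$ with $\sum1/p_r=1$. H\"older's inequality gives the bound $Q^{n-2}N^{w-n}$, which implies (i).

If a monomial of order at most $2k$ has the form $q_jR$ with $j>k$, then $R$ has order at most $k-1$, so $D_xR$ is reduced. We write $q_jR=\partial_x(q_{j-1}R)-q_{j-1}D_xR$ and iterate, and likewise for $\bar q_j$. This proves (ii).

If $s\leq k$, (iii) follows from (i) applied to the squared modulus. If $s>k$, we use \eqref{GN} with $1/p_r=j_r/2s$, unless some $j_r$ equals $k$, in which case we put that factor in $L^2$ and the others in $L^\infty$. In both cases we obtain $Q^{3-\vartheta}N^{k\vartheta}$, with $\vartheta=(s-\frac12)/(k-\frac12)\leq2$. Since $k\vartheta=s-\frac12+\frac\vartheta2$ and $Q^{2-\vartheta}\lesssim N^{1-\vartheta/2}$, we conclude.
\end{proof}

\subsection{Local Solutions}

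\begin{proposition}\label{local}
Smooth solutions of \eqref{flow} are unique and satisfy
\begin{equation}\label{L2}
\|q(t)\|_{L^2}\leq e^{Ct}\|q(0)\|_{L^2},\qquad C=\|\nabla X\|_{L^\infty}.
\end{equation}
If $L<\infty$, every smooth datum has a smooth solution on a time interval whose length depends only on a bound for $\|q(0)\|_{H^2}$.
\end{proposition}

\begin{proof}
The bound \eqref{L2} follows from $D_tq=iD_x(aq_1)+\nabla_qX$.

For existence we regularize as in \cite{DW}, and solve $\partial_tu=(\nu+i)aq_1+X$ with $0<\nu\leq1$. This is a strongly parabolic quasilinear system on a circle. It has a local smooth solution, which continues as long as its derivatives stay bounded \cite[Chapter 15]{Ta}. The computation leading to \eqref{Dq} gives
\[
D_tq_j=(\nu+i)a^{-j}D_x(a^{j+1}q_{j+1})+R_j .
\]
The monomials of $R_j$ have positive degree and order at most $j$, except for quadratic ones with indices $l,j+1-l$, where $1\leq l\leq j$. By the Moser estimates, $\|R_j\|_{L^2}\leq C_j(\|q\|_{H^2})\|q\|_{H^j}$. Pairing with $a^jq_j$ we find
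\[
\frac d{dt}E_j(u)+2\nu E_{j+1}(u)\leq C_j(\|q\|_{H^2})\|q\|_{H^j}^2,\qquad j\geq0.
\]
The cases $j\leq2$ control $\|q\|_{H^2}$ on an interval independent of $\nu$. All higher norms are then bounded on the same interval, and we let $\nu\to0$ using Ascoli's theorem.

Let now $u,\tilde u$ be smooth solutions which agree at $t=0$. In an embedding of $\Sigma$ we have $|\partial_t(\tilde u-u)|\lesssim|q_1|+|\tilde q_1|+|\tilde u-u|$. Hence for small times $\tilde u=\exp_uw$, with $w$ uniformly small and bounded in every $H^j$. The equation for $\tilde u$ expresses $D_tw$ as a smooth function of $(w,D_xw,D_x^2w)$ which vanishes at the origin. This function is affine in $D_x^2w$, with a coefficient independent of $D_xw$. Its linear part is the linearization of \eqref{flow},
\[
ia\big(D_x^2w+\mathrm{Riem}(w,q)q\big)+i(\nabla_wa)q_1+\nabla_wX,
\]
which has no first order term. So $D_tw=iaD_x^2w+O(|w|+|D_xw|^2)$. An integration by parts gives $\|D_xw\|_{L^4}^2\leq3\|w\|_{L^2}\|D_x^2w\|_{L^\infty}$. Therefore $\frac d{dt}\int a^{-1}|w|^2\leq C\int a^{-1}|w|^2$, and $w=0$.
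\end{proof}

\section{Modified Energies and Bilinear Estimates}

Throughout this section we fix an integer $k\geq8$ which is not a multiple of $3$. The other Sobolev norms will be reached by interpolation. We consider a smooth solution satisfying \eqref{hyp} on an interval $I=[t_0,t_1]$, and $\iint$ stands for integration over $I\times M$. Constants do not depend on $I$ or $N$.

\subsection{Modified Energies}
We start from the quadratic densities and fluxes
\begin{align*}
e_{2j}^0&=a^j|q_j|^2,& f_{2j}^0&=2a^{j+1}\Im(q_{j+1}\bar q_j),\\
e_{2j+1}^0&=a^{j+\frac12}\Im(q_{j+1}\bar q_j),& f_{2j+1}^0&=a^{j+\frac32}\big(2|q_{j+1}|^2-\tfrac12\partial_x^2|q_j|^2\big).
\end{align*}

\begin{proposition}\label{energy}
For $0\leq n\leq2k$ there are real
\[
e_n\in e_n^0+\cP_3^{n+2},\qquad f_n\in f_n^0+\cP_3^{n+3},\qquad r_n\in\cP_4^{n+4},
\]
with $e_n$ and $r_n$ reduced, such that
\begin{equation}\label{law}
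\partial_te_n+\partial_xf_n=r_n+\partial_t^Xe_n .
\end{equation}
The part of degree four of $r_{2k}$ is a sum of terms of two kinds:
\begin{itemize}
\item $c[m]$ with signs $(+,+,-,-)$ and $m(1,1,1,1)=0$;
\item $\Re(c[m])$ with signs $(+,+,+,-)$.
\end{itemize}
\end{proposition}

\begin{proof}
With variables $(\xi,\eta)$ and signs $(+,-)$ we have
\[
e_n^0=a^{n/2}[m],\qquad f_n^0=-ia^{n/2+1}[(\xi+\eta)m],
\]
where $m=(-\xi\eta)^j$ if $n=2j$, and $m=\frac1{2i}(\xi+\eta)(-\xi\eta)^j$ if $n=2j+1$. By \eqref{symb}, the real expression $\partial_t^0e_n^0+\partial_xf_n^0$ has no quadratic part.

Its cubic part comes from derivatives falling on $a$. Indeed the curvature terms of \eqref{Dq} only contribute in degree four or more, while up to terms of higher degree
\[
\partial_x^la=a(\bar\beta q_{l-1}+\beta\bar q_{l-1}),\qquad\partial_t^0a=ia^2(\bar\beta q_1-\beta\bar q_1).
\]
Give the variable $\theta$ to the factor $q$ which accompanies $\bar\beta$. By the Leibniz rule the cubic part is $2\Re(ia^{n/2+1}\bar\beta[S])$, with variables $(\theta,\xi,\eta)$, signs $(+,+,-)$, and
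\begin{align*}
\theta S={}&\big\{(\xi+\theta)\xi\,m(\xi+\theta,\eta)-\xi^2m(\xi,\eta)\big\}\\
&-\big\{(\eta-\theta)\eta\,m(\xi,\eta-\theta)-\eta^2m(\xi,\eta)\big\}\\
&+\tfrac n2\theta^2m(\xi,\eta)-\big(\tfrac n2+1\big)\theta(\xi+\eta)m(\xi,\eta).
\end{align*}
The four terms come respectively from $D_tq$, $D_t\bar q$, $\partial_ta^{n/2}$ and $\partial_xa^{n/2+1}$. On the plane $\Xi=\theta+\xi-\eta=0$ we have $\Omega=-2\theta\xi$ and
\[
\theta S=\xi\big\{\eta\big(m(\eta,\eta)-m(\xi,\xi)\big)-n\theta\,m(\xi,\eta)\big\}.
\]
Since $m$ is homogeneous of degree $n$, the last bracket is divisible by $\theta^2$. This is where the exponent of $a$ in $e_n^0$ matters. It follows that
\[
2S+\Omega\, U=\Xi\, V
\]
for polynomials $U,V$ of degrees $n-1$ and $n$, with $U=0$ if $n=0$. The procedure of Lemma \ref{prod}(ii) changes $U$ by a multiple of $\Xi$ so that $[U]$ is reduced. For even $n$, both $U$ and $V$ have real coefficients. We set
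\[
e_n=e_n^0+\Re\big(a^{n/2}\bar\beta[U]\big),\qquad f_n=f_n^0-\Re\big(ia^{n/2+1}\bar\beta[V]\big).
\]
By \eqref{symb}, $r_n:=\partial_t^0e_n+\partial_xf_n$ lies in $\cP_4^{n+4}$. Adding to $f_n$ an element of $\cP_4^{n+3}$, we make $r_n$ reduced.

It remains to describe $r_{2k}$. Work modulo terms of degree five or more. Let $\mathcal R$ be the real span of the monomials whose coefficient is a power of $a$ times
\begin{itemize}
\item $1$, in degree two;
\item $\beta$ or $\bar\beta$, in degree three;
\item one of $\kappa,\ \beta_0,\ |\beta|^2,\ \beta^2,\ \bar\beta^2,\ \beta_2,\ \bar\beta_2$, in degree four.
\end{itemize}
By \eqref{Dc}--\eqref{Dq}, $\mathcal R$ is stable under conjugation, $\partial_x$ and $i\partial_t^0$. It is also stable under the procedure of Lemma \ref{prod}(ii). Since it contains $e_{2k}$ and $if_{2k}$, it contains $ir_{2k}$.

Thus the quartic part of $r_{2k}$ is a sum of terms $\Re(ic\,\Pi)$. Here $c$ is a real multiple of a coefficient as above, and $\Pi$ is a product of four factors $q_j,\bar q_j$ of total order $2k$. If $c$ has spin $\pm2$, the term is of the second kind. Otherwise $c$ is a real function, $\Pi=q_{j_1}q_{j_2}\bar q_{j_3}\bar q_{j_4}$, and the term equals $\frac i2c(\Pi-\bar\Pi)$. At $(1,1,1,1)$ the symbol of $\Pi-\bar\Pi$ is $(-1)^{j_3+j_4}-(-1)^{j_1+j_2}$, which vanishes because the order is even.
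\end{proof}

Our modified energy is $\mathcal E_k(u)=\int_Me_{2k}\,dx$. By Lemma \ref{prod},
\begin{equation}\label{compare}
|\mathcal E_k(u)-E_k(u)|\lesssim QN^{2k-1}\lesssim N^{2k-\frac12}.
\end{equation}

\subsection{Reduction of the Remainders to Null Forms}
Lemma \ref{prod} only bounds $\int r_{2k}\,dx$ by $N^{2k+1}$, one power more than \eqref{key} allows. To recover it we introduce
\[
Z_{jl}=\partial_x(q_j\bar q_l),\qquad W_{jl}=q_{j+1}q_l-q_jq_{l+1}.
\]
These expressions and their conjugates are the \emph{null forms} of order $j+l+1$. If $m(\xi_1,\xi_2)$ is homogeneous and divisible by $\xi_1-\xi_2$, then $[m]$ is a combination of null forms of order $\deg m$. Only the $Z_{jl}$ occur if the two signs are opposite. We set
\begin{gather*}
\Theta_0=\sum_{j+l<k}N^{-2(j+l+1)}\iint|Z_{jl}|^2,\qquad
\Theta=\Theta_0+\sum_{j+l<k}N^{-2(j+l+1)}\iint|W_{jl}|^2,\\
Y=N^{-1}\int_IQ^2\,dt,\qquad B=N^{-1}+Y+\sqrt{\Theta Y}.
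\end{gather*}

\begin{lemma}\label{quintic}
If $1\leq\mu\leq k$ and $P\in\cP_5^{2\mu+4}$, then $|\iint P|\lesssim N^{2\mu}B$.
\end{lemma}

\begin{proof}
By Lemma \ref{prod}, terms of degree at least six contribute at most $C\int_IQ^4N^{2\mu-2}dt\lesssim N^{2\mu}Y$. We may therefore assume that $P=c[\xi_1^{j_1}\cdots\xi_5^{j_5}]$, where $\sum j_r=2\mu-1$ and all $j_r\leq k$. Call such a tuple admissible. A \emph{move} replaces two entries, whose sum is at most $k$, by two nonnegative integers with the same sum.

Suppose two tuples differ by a move on entries of sum $\nu\geq1$. The difference of the associated terms is a combination of null forms of order $\nu$, multiplied by a reduced cubic monomial of order $2\mu-1-\nu$. By Lemma \ref{prod}(iii) its integral is at most
\[
CN^\nu\sqrt\Theta\cdot N^{2\mu-\nu-\frac12}\Big(\int_IQ^2dt\Big)^{1/2}=CN^{2\mu}\sqrt{\Theta Y}.
\]

Any two admissible tuples are connected by moves. Indeed, the two smallest entries have sum at most $\frac25(2k-1)\leq k$, so one move creates a zero, and another brings it to the fifth place. Through that place, two moves transfer a unit from any positive entry to any entry smaller than $k$.

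For fixed $c$ and fixed signs, all admissible tuples therefore give the same integral $\mathcal I$, up to $O(N^{2\mu}\sqrt{\Theta Y})$. On the other hand, $c[\Xi\,\xi_1^{\mu-1}\xi_2^{\mu-1}]$ is a total derivative up to terms of degree six. Hence $(\sum_r\epsilon_r)\,\mathcal I=O(N^{2\mu}B)$. A sum of five signs cannot vanish, and the lemma follows.
\end{proof}

\begin{lemma}\label{quartic}
Let $1\leq\mu\leq k$, and let $c[m]$ have spin zero, degree four and order $2\mu$.
\begin{enumerate}
\item[(i)] If the signs are $(+,+,-,-)$ and $m(1,1,1,1)=0$, then $|\iint c[m]|\lesssim N^{2\mu}(\Theta_0+B)$.
\item[(ii)] If the signs are $(+,+,+,-)$ and $\mu=k$, then $|\iint c[m]|\lesssim N^{2k}(\Theta+B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $m=\Xi m_1+\Omega m_2$, and let $P=-ia^{-1}c[m_2]\in\cP_4^{2\mu+2}$. By \eqref{symb},
\[
c[m]-\partial_x(c[m_1])-\partial_tP+\partial_t^XP\in\cP_5^{2\mu+4}.
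\]
The space integrals of $P$ and $\partial_t^XP$ are $O(Q^2N^{2\mu-2})$. With Lemma \ref{quintic} this gives $|\iint c[m]|\lesssim N^{2\mu}B$. We may thus compute modulo the ideal $(\Xi,\Omega)$, and we denote this congruence by $\equiv$. By Cauchy--Schwarz, it suffices to reach a combination of products of two null forms of order $\mu$, both of type $Z$ in case (i).

{\em First case}. On $\Xi=0$ we use the coordinates
\[
\xi_1+\xi_2,\qquad\delta=\xi_1-\xi_3=\xi_4-\xi_2,\qquad\delta'=\xi_1-\xi_4=\xi_3-\xi_2,
\]
in which $\Omega=2\delta\delta'$. The permutation $(12)(34)$ fixes the first coordinate and changes the signs of $\delta$ and $\delta'$. After symmetrization, $m$ is thus even in $(\delta,\delta')$ and vanishes for $\delta=\delta'=0$. So $m\equiv\delta^2m_1+\delta'^2m_2$.

The class of $\delta^2m_1$ depends only on the restriction of $m_1$ to $\delta'=0$. There $\xi_4=\xi_1$ and $\xi_2=\xi_3$, and $m_1$ is a polynomial of degree $2\mu-2$ in $(\xi_1,\xi_3)$. Splitting each of its monomials into two of degree $\mu-1$, we get
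\[
\delta^2m_1\equiv\sum(\xi_1-\xi_3)\,m'(\xi_1,\xi_3)\cdot(\xi_4-\xi_2)\,m''(\xi_4,\xi_2),
\]
which has the required form. The term $\delta'^2m_2$ is symmetric.

{\em Second case}. Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric polynomials in $\xi_1,\xi_2,\xi_3$. On $\Xi=0$ we have $\xi_4=\sigma_1$ and $\Omega=-2\sigma_2$. After symmetrization, $m$ is congruent to a combination of the polynomials $\sigma_1^{2k-3n}\sigma_3^n$. Since $3$ does not divide $k$, we have $0\leq3n\leq2k-1$.

For such $n$ put $b=\max(0,2n-k+1)$. Then $b\leq2n$, and $2b\leq(2k+2)/3\leq k-2$ because $k\geq8$. Consider
\[
m_n=\big\{(\xi_1-\xi_2)^2(\xi_1\xi_2)^b(\xi_1+\xi_2)^{k-2-2b}\big\}\big\{(\xi_4-\xi_3)^{k-2n+b}\xi_3^{2n-b}\big\}.
\]
Each bracket has degree $k$ and is divisible by the difference of its two variables, so $m_n$ has the required form. With $p=\xi_1+\xi_2$ we have
\[
\xi_4-\xi_3\equiv p,\qquad\xi_1\xi_2\equiv-p\xi_3,\qquad(\xi_1-\xi_2)^2\equiv p(p+4\xi_3),\qquad\sigma_3\equiv-p\xi_3^2 .
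\]
Consequently
\[
m_n\equiv\pm\,\sigma_3^n\,(p+4\xi_3)\,p^{2k-1-3n}.
\]
The symmetrization of $(p+4\xi_3)p^{2k-1-3n}$ is positive at $(1,0,0)$, where $\sigma_2=\sigma_3=0$. Hence the symmetrization of $m_n$ is congruent to a nonzero multiple of $\sigma_1^{2k-3n}\sigma_3^n$, plus terms with higher powers of $\sigma_3$. This triangular system can be inverted, which completes the proof.
\end{proof}

\subsection{Bilinear Estimates for Nonlinear Solutions}

\begin{proposition}\label{bilinear}
We have $\Theta\lesssim N^{-1}+Y+|I|/L$.
\end{proposition}

\begin{proof}
Let $\chi(x)=\frac12\mathrm{sign}\,x$ if $L=\infty$, and let $\chi$ be the periodic function equal to $\frac12-\frac xL$ on $(0,L)$ otherwise. Then $|\chi|\leq\frac12$ and $\chi'=\delta_0-1/L$. For $\mu=j+l+1\leq k$ consider
\[
\mathcal M(t)=\int_{M\times M}\chi(x-y)\big(e_{2j+1}(x)e_{2l}(y)+e_{2l+1}(x)e_{2j}(y)\big)dx\,dy .
\]
For $n\leq2k-1$, Lemma \ref{prod} gives
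\[
\|e_n\|_{L^1}\lesssim N^n,\qquad\Big|\int_Mf_n\,dx\Big|\lesssim N^{n+1},\qquad\|r_n+\partial_t^Xe_n\|_{L^1}\lesssim Q^2N^n .
\]
Hence $|\mathcal M|\lesssim N^{2\mu-1}$, and by \eqref{law}
\begin{equation}\label{virial}
\frac d{dt}\mathcal M=\int_M\mathcal D\,dx+O\big(L^{-1}N^{2\mu}+Q^2N^{2\mu-1}\big),
\end{equation}
where
\[
\mathcal D=f_{2j+1}e_{2l}-e_{2j+1}f_{2l}+f_{2l+1}e_{2j}-e_{2l+1}f_{2j}.
\]
Modulo $\cP_5^{2\mu+4}$ we may replace $e_n,f_n$ by $e_n^0,f_n^0$. After one integration by parts in the terms containing $\partial_x^2$, and again modulo $\cP_5^{2\mu+4}$, the density $\mathcal D$ becomes $a^{\mu+1/2}$ times
\begin{multline*}
2|q_{j+1}|^2|q_l|^2+2|q_j|^2|q_{l+1}|^2+4\,\Re(q_{j+1}\bar q_j)\,\Re(q_{l+1}\bar q_l)\\
-4\,\Im(q_{j+1}\bar q_j)\,\Im(q_{l+1}\bar q_l)=2|Z_{jl}|^2 .
\end{multline*}
We integrate \eqref{virial} over $I$ and apply Lemma \ref{quintic}. Since $a$ is bounded from below, we obtain $\Theta_0\lesssim B+|I|/L$.

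Next, $|W_{jl}|^2$ has signs $(+,+,-,-)$ and a symbol divisible by $\xi_1-\xi_2$. So Lemma \ref{quartic}(i) gives $\Theta\lesssim\Theta_0+B$. Altogether
\[
\Theta\lesssim N^{-1}+Y+\sqrt{\Theta Y}+|I|/L .
\]
As $\Theta$ is finite, the square root can be absorbed.
\end{proof}

\section{Global existence and exponential growth}

This section proves Theorem \ref{main}, except for \eqref{poly}. We keep the setting of Section 3.

\begin{proposition}\label{increment}
We have
\[
\Big|E_k(u(t_1))-E_k(u(t_0))-\iint\partial_t^Xe_{2k}\Big|\lesssim N^{2k}\big(N^{-\frac12}+Y+|I|/L\big).
\]
\end{proposition}

\begin{proof}
Integrate \eqref{law} with $n=2k$ over $I\times M$. By Proposition \ref{energy} and Lemmas \ref{quintic} and \ref{quartic}, $|\iint r_{2k}|\lesssim N^{2k}(\Theta+B)$. It remains to apply Proposition \ref{bilinear} and \eqref{compare}.
\end{proof}

Lemma \ref{prod} gives $Y\lesssim|I|$ and $\|\partial_t^Xe_{2k}\|_{L^1}\lesssim N^{2k}$, so \eqref{key} holds. Take $N^{2k}=1+\max_IE_k(u)$, and apply \eqref{key} between $t_0$ and a time where the maximum is attained:
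\[
N^{2k}\leq1+E_k(u(t_0))+C|I|N^{2k}+CN^{2k-\frac12}.
\]
By Young's inequality there are $\tau,C'>0$, depending on $u$ only through $A$, such that
\begin{equation}\label{step}
\max_IE_k(u)\leq2E_k(u(t_0))+C'\qquad\text{if }|I|\leq\tau .
\end{equation}

Let $L<\infty$. On any bounded interval of existence, \eqref{L2} provides a value of $A$, and iterating \eqref{step} bounds $\|q\|_{H^k}$. By Proposition \ref{local} the solution is global. The bounds obtained depend only on the length of the time interval and on $\|q(0)\|_{H^k}$.

For $M=\R$ we approximate by long circles. Let $\zeta_n$ be a periodic zigzag function with slopes $\pm1$, equal to $x$ on $[-n,n]$, whose corners are smoothed at unit scale. The maps $\varphi\circ\zeta_n$ are periodic. The $H^k$ norms of their derivatives over one period are bounded uniformly in $n$, for each $k$. The corresponding global solutions are then bounded in the same norms, locally in time. A subsequence converges in $C^\infty_{loc}(\R^2)$, and by Fatou's lemma the limit is a global smooth solution with datum $\varphi$.

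Finally, if $\|q(t)\|_{L^2}\leq A$ for all $t$, then $\tau$ and $C'$ in \eqref{step} do not depend on time. Iteration gives \eqref{expo} for the values of $k$ fixed in Section 3, and hence for all $k$.

\section{Polynomial growth on the line}

We now prove \eqref{poly}. Let $L=\infty$, $I=[0,T]$ and $N^{2k}=1+\max_IE_k(u)$, with $k$ as in Section 3.

\begin{proposition}
Assume that $\mathrm{div}X=\nabla_Xa=0$ on the range of $u$. Then for $0\leq t\leq T$
\[
|E_k(u(t))-E_k(u(0))|\lesssim(1+T)N^{2k-\frac12}.
\]
\end{proposition}

\begin{proof}
The argument uses only \eqref{hyp}, so it suffices to treat $t=T$. On the line,
\[
\|q\|_{L^\infty}^3\leq\frac32\int_\R|q|\,\big|\partial_x|q|^2\big|\,dx\lesssim\|Z_{00}\|_{L^2(\R)}.
\]
Thus $\int_I\|q\|_{L^\infty}^6dt\lesssim N^2\Theta$. By H\"older's inequality and Proposition \ref{bilinear},
\[
Y\lesssim TN^{-1}+T^{\frac23}N^{-\frac13}(N^{-1}+Y)^{\frac13},
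\]
and therefore
\begin{equation}\label{Y}
Y\lesssim N^{-1}+TN^{-\frac12}.
\end{equation}

Next we treat the term containing $X$. Write $\nabla_wX=X'w+X''\bar w$, so that $2\Re X'=\mathrm{div}X$. By \eqref{Dc} and \eqref{Dq}, modulo $\cP_3^{2k+2}$,
\[
\partial_t^Xe_{2k}=\big(ka^{k-1}\nabla_Xa+a^k\,\mathrm{div}X\big)|q_k|^2+\Re(c\,q_k^2),\qquad c=2a^k\overline{X''}.
\]
The first term vanishes by assumption. For the second, let $P=\frac i2a^{-1}c\,q_{k-1}^2\in\cP_2^{2k}$. By \eqref{symb},
\[
c\,q_k^2-\partial_x(c\,q_{k-1}q_k)-\partial_tP+\partial_t^XP\in\cP_3^{2k+2}.
\]
The space integrals of $P$ and $\partial_t^XP$ are $O(N^{2k-2})$, and those of elements of $\cP_3^{2k+2}$ are $O(QN^{2k-1})$. Hence
\[
\Big|\iint\partial_t^Xe_{2k}\Big|\lesssim N^{2k-2}+N^{2k}Y .
\]
The claim follows from \eqref{Y} and Proposition \ref{increment}.
\end{proof}

We deduce that $N^{2k}\leq1+E_k(\varphi)+C(1+T)N^{2k-1/2}$, that is, $N\leq C(1+T)^2$. Since $\|q_j\|_{L^2}\lesssim N^j$ for all $j\leq k$, and $k$ can be taken arbitrarily large, \eqref{poly} is proved.

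\section{The Euler--Korteweg system and quasilinear NLS}

Both equations have the form \eqref{flow} on an open surface $\Sigma_0$, which is a cylinder or the plane. Any compact subset of $\Sigma_0$ has a neighbourhood that embeds in a torus, to which $g,a,X$ can be extended. The global solution given by Theorem \ref{main} has $\partial_tu$ bounded locally in time, and it solves the original equation as long as it stays in that neighbourhood. Hence there is a unique maximal smooth solution in $\Sigma_0$, and it can only stop by leaving every compact set.

If the solution stays in a compact set and $\|q\|_{L^2}$ is bounded, the growth bounds of Theorem \ref{main} apply. They transfer to ordinary Sobolev norms. Indeed, in coordinates $\partial_x^{k+1}u$ is a sum of monomials of weight $k+1$, so its $L^2$ norm is $O(N^k)$ by Lemma \ref{prod}(i).

\begin{proof}[Proof of Theorem \ref{mainEK}]
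Introducing a potential $\phi$ with $\partial_x\phi=v$, we rewrite \eqref{EK} as
\begin{align*}
\partial_t\rho&=-\partial_x(\rho\,\partial_x\phi),\\
\partial_t\phi&=K\partial_x^2\rho+\tfrac12K'(\partial_x\rho)^2-\tfrac12(\partial_x\phi)^2-G'(\rho).
\end{align*}
We view $u=(\rho,\phi)$ as a map into $\Sigma_0=(0,\infty)\times\R/\ell\Z$. Here $\ell=|\int_\T v_0|$ if $M=\T$ and this number is not zero, and $\ell=1$ otherwise.

For $g=K\,d\rho^2+\rho\,d\phi^2$, the components of $\nabla_x\partial_xu$ are
\[
K^{-1}\big(K\partial_x^2\rho+\tfrac12K'(\partial_x\rho)^2-\tfrac12(\partial_x\phi)^2\big),\qquad\rho^{-1}\partial_x(\rho\,\partial_x\phi).
\]
Moreover $J\partial_\rho=\sqrt{K/\rho}\,\partial_\phi$ and $J\partial_\phi=-\sqrt{\rho/K}\,\partial_\rho$. So the system is \eqref{flow} with
\[
a=\sqrt{\rho K(\rho)},\qquad X=-G'(\rho)\,\partial_\phi ,
\]
and $\mathrm{div}X=\nabla_Xa=0$. This proves the first part.

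For the second part, the equation for $\rho$ preserves the mean on $\T$, and the condition $\rho-\bar\rho\in L^2$ on $\R$. The energy $H$ is conserved. At each time $\rho$ takes the value $\bar\rho$ on $\T$, or tends to it at both ends of $\R$. Therefore, for every $x_0$,
\[
H(\rho_0,v_0)\geq\int_M\sqrt{2K(\rho)G(\rho)}\,|\partial_x\rho|\,dx\geq2\Big|\int_{\bar\rho}^{\rho(t,x_0)}\sqrt{2KG}\,d\rho\Big| .
\]
If $H(\rho_0,v_0)<H_*$, this confines $\rho$ to a fixed compact subset of $(0,\infty)$. Since also $\|q\|_{L^2}^2\leq2H(\rho_0,v_0)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainQ}]
On $\Sigma_0=\C$ take $a=\Lambda'(|z|^2)$ and
\[
g=|dz|^2+\tfrac\lambda2\big(d\,h(|z|^2)\big)^2=a^2\,(d|z|)^2+|z|^2(d\arg z)^2 .
\]
Let $\mathbf g$ be the matrix of $g$ in Cartesian coordinates. Computing the variation of $\frac12\int|\partial_x\psi|_g^2$ in two ways gives
\[
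\mathbf g\,\nabla_x\partial_x\psi=\partial_x^2\psi+\lambda h'(|\psi|^2)\,\partial_x^2\big(h(|\psi|^2)\big)\psi .
\]
Composing $\mathbf g$ with the Euclidean rotation of angle $\pi/2$ gives $\sqrt{\det\mathbf g}\,J=aJ$. So \eqref{QNLS} is \eqref{flow} with $X(z)=-if(|z|^2)z$. By rotation invariance, $\mathrm{div}X=\nabla_Xa=0$. As long as $\psi$ is bounded we have $|\partial_t\psi|\lesssim|q_1|+|\psi|$, so $\psi$ remains in $L^2$. This proves the first part.

The quantities $\|\psi\|_{L^2}$ and $\|q\|_{L^2}^2+\int_M\Phi(|\psi|^2)dx$ are conserved, where $q=\partial_x\psi$ is measured with $g$. Since $|\partial_x\Lambda(|\psi|^2)|\leq2|\psi||q|_g$, we have
\[
\Lambda(\|\psi\|_{L^\infty}^2)\leq C(1+\|q\|_{L^2}).
\]
By \eqref{subcrit}, $\Phi(r)\geq-r(C_\varepsilon+\varepsilon\Lambda(r)^2)$ for every $\varepsilon>0$. The conservation laws then give
\[
\|q\|_{L^2}^2\leq C_\varepsilon'+C\varepsilon\,(1+\|q\|_{L^2})^2 .
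\]
For small $\varepsilon$ this bounds $\|q\|_{L^2}$ uniformly in time. As $\Lambda(r)\to\infty$, it also bounds $\|\psi\|_{L^\infty}$, and the theorem follows.
\end{proof}

\end{document}
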